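# Ising model on planar maps with arbitrary degrees: universality via charged trees and absence of phase transition in a magnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ferromagnetic Ising model on planar maps whose vertex degrees lie between 3 and a fixed bound and carry arbitrary non-negative weights. We prove that there is no phase transition in a non-zero magnetic field, at any temperature. The Lee–Yang theorem cannot be used for this, since its circle property does not survive the summation over maps. At zero field, the magnetization is either analytic, or discontinuous, or of order $h^{1/5}$. We also prove that the counting exponent is always $5/2$ or $7/3$, even when the two spins have unrelated degree weights.

The proofs rest on the blossoming bijection of Albenque, Ménard and Tokka. We show that its series of trees of positive charge, suitably normalized, keep non-negative coefficients in the ferromagnetic regime. This reduces the singularity analysis to the ordering of four real numbers.

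## Introduction

Planar maps carrying a spin system are the standard discrete model of two-dimensional quantum gravity coupled to matter. The Ising model on cubic and quartic maps was solved with matrix integrals by Kazakov [Ka] and by Boulatov and Kazakov [BK]. They found that the partition function in size $n$ has a polynomial correction $n^{-5/2}$, except at one temperature and zero field. There the correction is $n^{-7/3}$, and a small field $h$ induces a magnetization of order $h^{1/5}$.

Rigorous results followed, through bijections [BMS], functional equations [BBM, AMS, CT] and Riemann–Hilbert analysis [DHL]. Their asymptotic parts concern triangulations, cubic maps or quartic maps, and start from an explicit algebraic equation. The closest to our work is that of Tokka [To], who establishes the critical exponents of quartic maps. His asymptotics hold for weak fields, and he expects them to hold for all fields.

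Two questions arise for general degrees. The first is whether a transition can occur in a non-zero field. On a fixed graph, the theorem of Lee and Yang [LY] excludes this, by placing the zeros of the partition function on a circle. For the sum over quartic maps, the same location of the zeros was observed in small sizes [St, AAM, AAD], and the lack of a theorem is stressed in [AAM]. For general weights the circle property is false (Remark 4.2). For non-planar random regular graphs, the absence of a transition is shown in [BRW].

The second question is which critical behaviours are possible. When weights of both signs are allowed, the two-matrix model has infinitely many types of critical points [DKK]. One would like to know which of them occur for a probability measure on maps.

In this article, we answer both questions for bounded degrees, all at least 3. The free energy is analytic at every non-zero field (Theorem 4.1). It has exactly three possible behaviours at zero field (Theorem 4.3). For arbitrary weights on the two spins, the only counting exponents are $5/2$ and $7/3$ (Theorem 3.1).

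Our tool is the bijection of Albenque, Ménard and Tokka [AMT] between well-charged trees and bipartite maps with a marked face. Ferromagnetic weights are reached from bipartite maps by a substitution that introduces signs, so the theory of positive algebraic systems does not apply. It is shown in [AMT] that the series of charge 1 stays non-negative, because it counts Ising maps. We extend this to every positive charge, using the fact that their bijection allows a root of any degree. The tree series then define two convex functions. Each crosses the level 1 twice, and the singularity is determined by which crossings collide.

Several ingredients are classical. The parametrization by two Laurent polynomials, its variation formula and the link between cusps and critical points come from the two-matrix model [DKK, Ey]; see [AB] for a bijective account of the parametrization. The role of common critical points in the Jacobian appears in [KT]. Our use of Rouché's theorem is Pellet's argument, and Appendix A is a gasket decomposition in the spirit of [BBG].

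We do not treat unbounded degrees, and we do not determine which temperatures give each of the three behaviours at zero field.

**Outline.** Section 1 defines the model and transfers the results of [AMT] to the ferromagnetic regime. Section 2 proves the positivity and locates the cusps. Section 3 derives the counting exponents, and Section 4 treats the magnetic field. Section 5 works out the quartic case. Appendix A proves a lemma used to exclude non-positive cusps.

## 1. Preliminaries and background

### 1.1. Ising maps

An *Ising map* is a planar map whose vertices are colored white or black, with no constraint on adjacent colors. Maps are rooted at a corner.

Fix $c\in(0,1)$ and two non-negative sequences $p=(p_k)_{3\le k\le\Delta}$ and $q=(q_k)_{3\le k\le\Delta}$, neither identically zero. The weight of an Ising map is the product of:

- $p_k$ per white vertex and $q_k$ per black vertex of degree $k$;
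- $1/(1-c^2)$ per monochromatic edge and $c/(1-c^2)$ per frustrated edge;
- $u$ per face.

A constant factor per edge can be absorbed in the vertex weights. This is therefore the usual model with weight $\nu=1/c>1$ per monochromatic edge.

For $k\ge1$, let $W_k^\circ(u)$ count the maps whose root vertex is white of degree $k$, this vertex having weight 1. Set $D_k^\circ=\partial_uW_k^\circ$ and $M_\circ=\sum_kp_kW_k^\circ$, and define the black series likewise. The *partition function* of maps with $n$ faces is
$$Z_n=[u^n](M_\circ+M_\bullet).$$
Let $P(u)$ count the maps with one white leaf and one black leaf, both of weight 1. In all these families, a map with $n$ faces has at most $2n$ weighted vertices, so the series converge near $0$.

We put $\delta=\gcd\{n-2:Z_n>0\}$, and asymptotics are always taken along $n\equiv2\pmod\delta$. The *even case* is the case where $p_k=q_k=0$ for all odd $k$.

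### 1.2. Well-charged trees

**Theorem 1.1** ([AMT, Theorem 2.5, Sections 3 and 4]). *Give bipartite maps a weight $t_k^\circ$ or $t_k^\bullet$ per white or black vertex of degree $k$, and $u$ per face. The series $\mathsf B=\sum_{k\le1}\mathsf B_k\xi^k$ and $\mathsf W=\sum_{k\ge0}\mathsf W_k\xi^k$ of planted well-charged trees are determined by*
$$\mathsf B=[\xi^{\le1}]\sum_kt_k^\bullet(u/\xi+\mathsf W)^{k-1},\qquad \mathsf W=[\xi^{\ge0}]\sum_kt_k^\circ(\xi+\mathsf B)^{k-1}.$$
*The series $[\xi^0](\xi+\mathsf B)^k$ and $[\xi^0](u/\xi+\mathsf W)^k$ count the maps with a marked face and a white, respectively black, root vertex of degree $k$. The marked face and the root vertex are unweighted. The series $u(1+\mathsf B_1)$ counts the maps with a distinguished unweighted leaf of each color.*

*If $t_2^\circ=t_2^\bullet=\nu$, erasing the non-root vertices of degree 2 gives Ising maps with weight $\nu/(1-\nu^2)$ per monochromatic edge and $1/(1-\nu^2)$ per frustrated edge.*

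Set $V_\circ(x)=x^2/2-\sum p_kx^k/k$ and $V_\bullet(y)=y^2/2-\sum q_ky^k/k$.

**Proposition 1.2.** *There are Laurent polynomials*
$$x(z)=z+\sum_{k=0}^{\Delta-1}a_kz^{-k},\qquad y(z)=\frac Pz+\sum_{k=0}^{\Delta-1}b_kz^k,\tag{1.1}$$
*with coefficients in $\mathbb R[[u]]$, such that $[z^0]x^k=D_k^\circ$, $[z^0]y^k=D_k^\bullet$, and*
$$cy=V_\circ'(x)-\frac ux+O(z^{-2})\ \ (z\to\infty),\qquad cx=V_\bullet'(y)-\frac uy+O(z^{2})\ \ (z\to0).\tag{1.2}$$
*They are odd in the even case.*

*Proof.* Take $t_1^\circ=t_1^\bullet=0$ and $t_2^\circ=t_2^\bullet=\nu$, and solve the tree equations order by order in the other weights. Their linear part has determinant $(1-\nu^2)^2$, so every coefficient lies in $\mathbb Q[u,\nu,(1-\nu^2)^{-1}]$. The identities of Theorem 1.1 are thus identities between rational functions of $\nu$, and we may set $\nu=1/c$.

Let $\lambda^2=-c$, and take $t_k^\circ=\lambda^{-k}p_k$ and $t_k^\bullet=\lambda^{-k}q_k$ for $k\ge3$. By homogeneity, each power of $u$ receives finitely many terms. The factor $\lambda^{-2}$ per edge turns the edge weights of Theorem 1.1 into those of Section 1.1. Put
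$$z=(1+\mathsf B_1)\xi/\lambda,\qquad x=(\xi+\mathsf B)/\lambda,\qquad y=(u/\xi+\mathsf W)/\lambda .$$
This gives (1.1) and the constant terms of $x^k$ and $y^k$.

The equation for $\mathsf B$ is the second relation in (1.2). The equation for $\mathsf W$ says that $cy-V_\circ'(x)=O(1/z)$. Its leading coefficient is $-u$ because $x\,dy+y\,dx$ has no residue. ∎

Exchanging the two colors exchanges $x$ and $y$ and replaces $z$ by $P/z$.

### 1.3. Variation formula and cusps

Let $\mathcal X$ be the space of pairs of the form (1.1), with complex coefficients and $P\ne0$. In the even case we keep only odd pairs. Each pair determines a unique number $u$ and unique polynomials $V_\circ',V_\bullet'$ of degree less than $\Delta$ satisfying (1.2). This defines a regular map
$$\Pi:(x,y)\mapsto(u,V_\circ',V_\bullet')$$
between spaces of the same dimension. A *cusp* of a pair is a common zero of $x'$ and $y'$ in $\mathbb C^*$. We write $[\,\cdot\,]_{>0}$ and $[\,\cdot\,]_{<0}$ for the parts with positive and negative exponents.

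**Lemma 1.3.**

1. *For any tangent vector to $\mathcal X$, denoted by a dot,*
$$c(\dot y\,x'-\dot x\,y')=\frac{d}{dz}\Big([\dot V_\circ(x)]_{>0}-[\dot V_\bullet(y)]_{<0}\Big)-\frac{\dot u}{z}.\tag{1.3}$$
2. *If there is no cusp, $d\Pi$ is invertible. If the only cusp is $z_0$ (or $\pm z_0$ in the even case) and $x''(z_0)\ne0$, its kernel is spanned by one vector $(fx',fy')$, where $f$ has a simple pole at $z_0$.*
3. *The fibers of $\Pi$ on which $V_\circ'$ and $V_\bullet'$ have degree at least 2 are finite.*

*Proof.* (1) Vary the first relation of (1.2) at fixed $x$. The left side of (1.3) is then $(\dot V_\circ(x))'-\dot u/z+O(z^{-2})$ at infinity. Varying the second relation at fixed $y$ shows that it is $-(\dot V_\bullet(y))'-\dot u/z+O(1)$ at $0$. These two expansions determine a Laurent polynomial.

(2) By (1), the kernel is defined by $\dot y\,x'=\dot x\,y'$. The rational function $f=\dot x/x'=\dot y/y'$ is bounded at infinity and vanishes at $0$. Its poles are cusps, and their order is at most the order of vanishing of $x'$. So $f=0$ when there is no cusp. In the second situation, $f$ is any multiple of $z/(z-z_0)$, or of $z/(z^2-z_0^2)$ in the even case.

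(3) An infinite fiber contains a non-constant analytic arc. Along it $\dot y\,x'=\dot x\,y'$, so the plane curve parametrized by $(x,y)$ does not move.

The ratio $y/x$ tends to $\infty$ as $z\to\infty$ and to $0$ as $z\to0$, and $x$ has a simple pole at infinity. Hence the parametrization is birational, and two such parametrizations of one curve differ by a Möbius map fixing $0$ and $\infty$. The condition $x\sim z$ makes this map the identity, a contradiction. ∎

By (1.3), the pair of Proposition 1.2 satisfies
$$c(\partial_uy\,x'-\partial_ux\,y')=-1/z.\tag{1.4}$$
In particular, it has no cusp at any $u\neq0$ where it is analytic.

## 2. Positivity of charged trees and location of the cusps

### 2.1. Trees of positive charge

Up to normalization, $[z^j]x^m$ is the series of well-charged trees of charge $j$ with a white root of degree $m$. These are the trees that encode the trumpets of [AMT].

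**Lemma 2.1.** *For $m\ge j\ge1$, there is a polynomial $T_{m,j}$ with non-negative coefficients such that*
$$[z^j]x^m=T_{m,j}(D_1^\circ,D_2^\circ,\dots),\qquad P^{-j}[z^{-j}]y^m=T_{m,j}(D_1^\bullet,D_2^\bullet,\dots).$$
*Moreover $T_{m,m}=1$ and $T_{m,m-1}=mD_1$.*

*Proof.* Let $z(x)$ be the inverse of $x(z)$ near infinity. Changing variables in a residue gives $D_k^\circ=[x^{-k-1}]\frac{d}{dx}\log z(x)$, so that
$$\frac1{z(x)}=\frac1x\exp\Big(\sum_{k\ge1}\frac{D_k^\circ}{k\,x^k}\Big).$$
By Lagrange inversion, $[z^j]x^m=\frac mj[x^{-m}]z(x)^{-j}$. This proves the first formula, and the second follows by exchanging colors. ∎

For $k\ge0$, define the series with non-negative coefficients
$$\beta_k^\circ=(k+1)\sum_{m\ge k+2}p_m\,T_{m-1,k+1}(D_1^\circ,D_2^\circ,\dots),$$
and define $\beta_k^\bullet$ likewise. By (1.2),
$$cy=\frac{cP}z+cD_1^\bullet+z-\sum_k\frac{\beta_k^\circ z^{k+1}}{k+1},\qquad cx=cz+cD_1^\circ+\frac Pz-\sum_k\frac{\beta_k^\bullet(P/z)^{k+1}}{k+1}.\tag{2.1}$$
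If $d$ is the largest degree with $p_d>0$, then, with $p_2=0$,
$$\beta_{d-2}^\circ=(d-1)p_d,\qquad\beta_{d-3}^\circ=(d-2)\big(p_{d-1}+(d-1)p_dD_1^\circ\big).\tag{2.2}$$

Let $\rho$ be the smallest radius of convergence of $P$, $D_1^\circ$, $D_1^\bullet$ and the $\beta_k^\circ,\beta_k^\bullet$. For $u>0$, put $s=z/\sqrt P$ and
$$\Psi_\circ(s)=\frac c{s^2}+\sum_k\beta_k^\circ P^{k/2}s^k,\qquad\Psi_\bullet(s)=\frac c{s^2}+\sum_k\beta_k^\bullet P^{k/2}s^k.$$
On $s>0$, these functions increase with $u$ and are strictly convex in $\log s$. Differentiating (2.1) gives
$$cy'(z)=1-\Psi_\circ(s),\qquad cx'(z)=-s^{-2}\big(1-\Psi_\bullet(1/s)\big).\tag{2.3}$$

The following theorem describes all the cusps in the closed disk of convergence.

**Theorem 2.2.** *The radius $\rho$ is finite, the above series converge at $\rho$, and $P(u)\ne0$ for $0<|u|\le\rho$. Moreover:*

1. *For $u\in(0,\rho]$, each of $x'$ and $y'$ has two positive zeros, counted with multiplicity. In the variable $s$, call them $s_1\le s_3$ for $x'$ and $s_2\le s_4$ for $y'$. Then $s_1\le s_2\le s_3\le s_4$, and the inequalities are strict for $u<\rho$.*
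2. *There is no cusp if $0<|u|\le\rho$ and $u^\delta\ne\rho^\delta$.*
3. *At $u=\rho$ there is at least one cusp. All cusps are positive, up to sign in the even case.*

We classify the parameters $(c,p,q)$ by the configuration at $u=\rho$. They are

- *generic* if $s_1<s_2$ or $s_3<s_4$;
- *at coexistence* if $s_1=s_2<s_3=s_4$;
- *critical* if $s_1=s_2=s_3=s_4$.

There are two positive cusps at coexistence, and one otherwise. Exchanging colors replaces $s_i$ by $1/s_{5-i}$. In the generic case, we name the colors so that $s_1<s_2$; the cusp is then at $s_3$.

With this convention, $x'$ has a simple zero at each cusp, except in the critical case where the zero is double.

### 2.2. Proof of Theorem 2.2

*Positive zeros.* We have $P(0)=0$ and $D_k^\circ(0)=D_k^\bullet(0)=0$, hence $\beta_0^\circ(0)=\beta_0^\bullet(0)=0$. Both functions $\Psi$ therefore tend to $c/s^2$ as $u\downarrow0$. For small $u$, the four zeros exist, and
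$$(s_1,s_2,s_3,s_4)\longrightarrow(0,\sqrt c,1/\sqrt c,\infty).$$

Let $(0,u^*)$ be the largest subinterval of $(0,\rho)$ on which they exist and are strictly ordered. The intervals $(s_1,s_3)$ and $(s_2,s_4)$ shrink as $u$ increases. Any $s\in(s_2,s_3)$ lies in $(\sqrt c,1/\sqrt c)$ and satisfies $\Psi_\circ(s)<1$ and $\Psi_\bullet(1/s)<1$. So the coefficients of $\Psi_\circ$ and $\Psi_\bullet$ are bounded on $(0,u^*)$.

By (2.2), $P$ is bounded, so $u^*<\infty$. Then all the $\beta_k$ are bounded near $u^*$, and so are $D_1^\circ$ and $D_1^\bullet$, again by (2.2). Thus all the series converge at $u^*$, and the weak inequalities hold there.

If $u^*<\rho$, there is no cusp at $u^*$, by (1.4). The inequalities would then be strict at $u^*$ and slightly beyond. Hence $u^*=\rho$, which proves (1).

Finally, $u=-c\,[z^{-1}]yx'=-c(P-\sum_kka_kb_k)$, and $P$ divides $a_k$ for $k\ge1$ by (2.1). So $P(u)\ne0$ for $0<|u|\le\rho$.

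*Complex values of $u$.* Let $\mathcal D=\{0<|u|\le\rho,\ u^\delta\ne\rho^\delta\}$. Cutting a non-separating edge of a map with $n$ faces gives a map with two leaves and $n-1$ faces. So the exponents occurring in $P/u$ include $0$ and every $n-2$ with $Z_n>0$. It follows that $|P(u)|<P(\rho)$ on $\mathcal D$.

Fix $s^*\in[s_2(\rho),s_3(\rho)]$. For $u\in\mathcal D$, on the circle $|z|=s^*|P(u)|^{1/2}$, we then have $|\Psi_\circ(s)|<1$ and $|\Psi_\bullet(1/s)|<1$. By (2.3), neither $x'$ nor $y'$ vanishes on this circle. By Rouché's theorem, $y'$ has exactly two zeros inside it, and $x'$ has exactly two zeros $z_\pm$ outside it. For positive $u$, these are $z_+=\sqrt P\,s_3$ and a negative number $z_-$.

We need the following lemma, which is proved in Appendix A.

**Lemma 2.3.** *There are power series $R,S,A,\tilde B$ in $u$, with non-negative coefficients and convergent at $\rho$, with the following properties, where $B=\sqrt R\,\tilde B$.*

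1. *$R(u)\ne0$ for $0<|u|\le\rho$, and $|A|+|B|<1$ on $\mathcal D$.*
2. *$A(\rho)+B(\rho)\le1$, and $B(\rho)>0$ outside the even case.*
3. *For small $u>0$,*
$$x(z_\pm)=S\pm2\sqrt R,\qquad2c^2y'(z_\pm)^2=\pm\sqrt R\,(1-A\mp B)^2\,x''(z_\pm).\tag{2.4}$$

Symmetric functions of $z_\pm$ are analytic in the interior of $\mathcal D$ and continuous on $\mathcal D$. So the following consequences of (2.4) hold on all of $\mathcal D$:
$$\big(x(z_+)-x(z_-)\big)^2=16R,$$
$$4c^4y'(z_+)^2y'(z_-)^2=-R\big((1-A)^2-B^2\big)^2x''(z_+)x''(z_-).$$
The first shows that $z_+\ne z_-$, so both zeros are simple. The second then shows that $y'(z_\pm)\ne0$. There is thus no cusp outside the circle, and none inside it by exchanging colors. This proves (2).

*The point $u=\rho$.* For $u<\rho$, Rouché's theorem applies to $x'$ on every circle with $s_1<|s|<s_3$. In the limit $u=\rho$, we get $|z_-|\ge z_+$, and the zeros of $x'$ other than $z_\pm$ satisfy $|s|\le s_1$. In the even case $z_-=-z_+$, so no cusp has $|s|>s_3$.

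Outside the even case, there are maps with a single leaf, so $D_1^\circ,D_1^\bullet>0$. By (2.2), each $\Psi$ then contains an odd power of $s$. Hence $\Psi_\bullet(-1/s_3)<1$, so $|z_-|>z_+$ and $z_-$ is a simple zero. The identity (2.4) extends along $(0,\rho]$, and $1-A+B\ge2B>0$ at $\rho$. Thus $y'(z_-)\ne0$, and again no cusp has $|s|>s_3$.

By symmetry, no cusp has $|s|<s_2$. A cusp with $s_2\le|s|\le s_3$ satisfies $1=\Psi_\circ(s)$ and $\Psi_\circ(|s|)\le1$, so every non-zero term of $\Psi_\circ(s)$ is positive. This forces $s^2>0$, and $s>0$ outside the even case.

If there were no cusp, Lemma 1.3(2) would continue all our series analytically across $\rho$. This contradicts Pringsheim's theorem. ∎

### 2.3. Shape of the cusps

**Proposition 2.4.** *At $u=\rho$, the slope $y'/x'$ is holomorphic at each positive cusp, with non-zero derivative.*

*Proof.* Define two polynomials by
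$$s^2(1-\Psi_\circ(s))=(s-s_2)(s_4-s)U_\circ(s),\qquad s^2(1-\Psi_\bullet(s))=(s-s_3^{-1})(s_1^{-1}-s)U_\bullet(s).$$
Taking a second divided difference gives
$$U_\circ(s)=-1+\sum_k\beta_k^\circ P^{k/2}\,\mathrm h_k(s_2,s_4,s),$$
where $\mathrm h_k$ is the complete symmetric polynomial. Also $U_\circ(0)=c/(s_2s_4)>0$. So $U_\circ$ is non-constant with non-negative coefficients, and so is $U_\bullet$.

The function $K(s)=U_\circ(s)/U_\bullet(1/s)$ is therefore positive with positive derivative on $s>0$. By (2.3),
$$\frac{y'}{x'}=-s_1s_3\,\frac{(s-s_2)(s_4-s)}{(s-s_1)(s_3-s)}\,K(s).$$

Suppose that $s_3=s_4$. The slope is then a non-zero multiple of $K(s)(s-s_2)/(s-s_1)$. If $s_1=s_2$, or if $s_1<s_2<s_3$, its logarithmic derivative at $s_3$ is at least $K'/K>0$. If $s_1<s_2=s_3$, it has a simple zero at $s_3$. The second cusp at coexistence is handled by exchanging colors.

There remains the case $s_1<s_2=s_3<s_4$. Put $s=e^\tau$ and $G_\circ(\tau)=e^\tau(1-\Psi_\circ(e^\tau))$, and define $G_\bullet$ likewise. The slope is $-G_\circ(\tau)/G_\bullet(-\tau)$, and its logarithmic derivative at the cusp is
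$$\frac{G_\circ''(\tau)}{2G_\circ'(\tau)}+\frac{G_\bullet''(-\tau)}{2G_\bullet'(-\tau)}.$$
Each $G$ is evaluated at the smaller of its two zeros, so the denominators are positive. The numerators are negative, because
$$G''-G=-\sum_kk(k+2)\beta_kP^{k/2}e^{(k+1)\tau}<0.\qquad∎$$

## 3. Enumerative consequences

We now turn the description of the cusps into asymptotics.

**Theorem 3.1.** *For all $(c,p,q)$ there is $C>0$ such that*
$$Z_n\sim\begin{cases}C\rho^{-n}n^{-7/3}&\text{if the parameters are critical,}\\ C\rho^{-n}n^{-5/2}&\text{otherwise.}\end{cases}$$
*The same holds if the color of the root is prescribed.*

### 3.1. Local behaviour near a cusp

The next lemma will be used twice: for the variable $u$ here, and for the field in Section 4.

**Lemma 3.2.** *Let $(m,j)$ be $(2,0)$, $(3,0)$ or $(3,1)$, and let $(x,y)\in\mathcal X$ be given by convergent Puiseux series in $\varepsilon\ge0$. Assume the following.*

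- *At $\varepsilon=0$, $x'$ has a zero of order $m-1$ at $z_0$, and $y'/x'$ is holomorphic at $z_0$, with value $\lambda$ and non-zero derivative. Put $v=y-\lambda x$.*
- *For $\varepsilon>0$, the zeros of $x'v'$ near $z_0$ do not all coincide.*
- *For some zero $a=a(\varepsilon)\to z_0$ of $x'$, we have $\partial_\varepsilon y\,x'-\partial_\varepsilon x\,y'=(z-a)^jF$, where $F(z,\varepsilon)$ is continuous and non-zero at $(z_0,0)$.*

*Let $r=\varepsilon^{1/(2m-j)}$. There are polynomials $\phi,\psi$ of degrees $m$ and $m+1$, and $\kappa\ne0$, such that*
$$r^{1-m}x'(a+r\sigma)\to\phi'(\sigma),\qquad r^{-m}v'(a+r\sigma)\to\psi'(\sigma)$$
*locally uniformly in $\sigma$, and*
$$(m+1)\psi\phi'-m\phi\psi'=\kappa\sigma^j.\tag{3.1}$$
*If $m=3$ and $\phi'$ has a double root, then $j=0$ and $\psi'(0)\ne0$.*

*Proof.* At $\varepsilon=0$, $v'$ has a zero of order $m$ at $z_0$. The zeros of $x'v'$ tending to $z_0$ are Puiseux series. Let $\varepsilon^\theta$ be the order of their largest distance to $a$, and take $r=\varepsilon^\theta$ for now. Set
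$$\Phi=r^{-m}\big(x(a+r\sigma)-x(a)\big),\qquad\Upsilon=r^{-m-1}\big(v(a+r\sigma)-v(a)\big).$$
Factoring $x'$ and $v'$ shows that these functions are holomorphic in $\sigma$ and a root of $\varepsilon$. They converge to polynomials $\phi,\psi$ of degrees $m$ and $m+1$, while $\varepsilon\partial_\varepsilon\Phi$ and $\varepsilon\partial_\varepsilon\Upsilon$ tend to $0$. By the choice of $\theta$, the polynomial $\phi'\psi'$ has a non-zero root, in addition to the root $0$ of $\phi'$.

The expression $\partial_\varepsilon y\,x'-\partial_\varepsilon x\,y'$ is unchanged if $y$ is replaced by $v$, and if $\partial_\varepsilon$ is taken at fixed $\sigma$. Hence
$$\alpha_1\Phi'+\alpha_2\Upsilon'+\theta\,\frac{r^{2m}}\varepsilon\Big((m+1)\Upsilon\Phi'-m\Phi\Upsilon'+o(1)\Big)=r^j\sigma^jF,$$
where $\alpha_1,\alpha_2$ are Puiseux series independent of $\sigma$.

Divide by the largest of $|\alpha_1|$, $|\alpha_2|$, $r^{2m}/\varepsilon$ and $r^j$, and let $\varepsilon\to0$. We obtain a non-trivial linear relation between $\phi'$, $\psi'$, $\sigma^j$ and the left side of (3.1). The first three have distinct degrees, so the last one has a non-zero coefficient. Adding constants to $\phi$ and $\psi$ absorbs the terms in $\phi'$ and $\psi'$. This gives (3.1) for some $\kappa$.

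If $\kappa=0$, then $\psi^m/\phi^{m+1}$ is constant, so $\phi$ and $\psi$ are powers of one linear polynomial. This is impossible, since $\phi'\psi'$ has two distinct roots. So $\kappa\ne0$, and both $r^{2m}/\varepsilon$ and $r^j$ have the maximal order. Thus $\theta=1/(2m-j)$.

For the last claim, normalize $\phi=\sigma^3+b$ and $\psi=\sigma^4+\sum_{i\le3}e_i\sigma^i$. In $4\psi\phi'-3\phi\psi'$, the coefficients of $\sigma^4$, $\sigma$ and $1$ are $6e_2$, $-6be_2$ and $-3be_1$. So $e_2=0$, which excludes $j=1$, and then $e_1\ne0$. ∎

### 3.2. Proof of Theorem 3.1

Let $H(x)=\sum p_kx^k$, so that $M_\circ'=[z^0]H(x)$. For $0<u<\rho$, put $f=\partial_ux/x'$. Then $M_\circ''$ is the integral of $f\cdot(H(x))'\,dz/(2i\pi z)$ over a large circle. Since $f$ is bounded at infinity, we may replace $H(x)$ by $[H(x)]_{>0}$. By (1.4),
$$f=\frac{\partial_uy}{y'}+\frac1{czx'y'},$$
which vanishes at $0$. The poles of $f$ are zeros of $x'$, and the first term is regular there. Therefore
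$$M_\circ''=\sum_{x'(a)=0}\operatorname*{Res}_{z=a}\frac{E_\circ(z)\,dz}{x'y'},\qquad E_\circ=\frac{([H(x)]_{>0})'}{cz^2}.\tag{3.2}$$
By Lemma 2.1, $E_\circ>0$ on the positive axis.

Let $\varepsilon=\rho-u\downarrow0$. The zeros that do not approach a cusp contribute $O(1)$, since their residues add up to integrals over fixed circles. In the even case, opposite zeros contribute equally.

The remaining zeros are among $s_1$ and $s_3$. By (2.3) and Theorem 2.2(1), $x''$ and $y'$ are both negative at $s_1$ and both positive at $s_3$. So their residues $E_\circ/(x''y')$ are positive.

The pair $(x,y)$ is algebraic in $u$, being given by a local inverse of $\Pi$. By Proposition 2.4 and (1.4), Lemma 3.2 applies at each positive cusp with $j=0$. Here $m=3$ in the critical case, and $m=2$ otherwise. By (3.1), $\phi'$ and $\psi'$ have no common root.

When $m=3$, the function $v'$ agrees with $y'$ at $s_1$ and $s_3$, so it vanishes between them. A double root of $\phi'$ would thus give $\psi'(0)=0$, which the lemma excludes. In both cases, the zeros of $x'$ near the cusp satisfy
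$$|x''|\asymp r^{m-2},\qquad|y'|=|v'|\asymp r^m,\qquad r=\varepsilon^{1/(2m)}.$$
Hence $M_\circ''\asymp\varepsilon^{1/m-1}$. Since $M_\circ''$ is algebraic, it is equivalent to a positive multiple of this power.

Exchanging colors in (3.2) expresses $M_\bullet''$ as minus the sum of the residues of $E_\bullet\,dz/(x'y')$ at the zeros of $y'$, with $E_\bullet>0$ on the positive axis. Near a cusp, the residues at the zeros of $x'$ and of $y'$ add up to $O(1)$. So the same estimate holds for $M_\bullet''$.

Both series are power series in $u^\delta$. By Theorem 2.2(2) and Lemma 1.3(2), their only singularity in the closed disk is $u^\delta=\rho^\delta$. The transfer theorem [FS, Chapter VI] shows that their coefficients are equivalent to positive multiples of $\rho^{-n}n^{-1/m}$. Dividing by $n(n-1)$ concludes the proof. ∎

### 3.3. Stability of generic parameters

**Proposition 3.3.** *Let $(c,p,q)$ be generic, and let $c$ and the non-zero weights vary in a small complex neighborhood. There are non-vanishing analytic functions $C$ and $\rho$ of these parameters such that, uniformly,*
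$$Z_n=C\rho^{-n}n^{-5/2}\big(1+O(1/n)\big).$$
*The pair $(x,y)$ at $u=\rho$ is also analytic in the parameters.*

*Proof.* Work near the pair at $u=\rho$, and let $z_0$ be its positive cusp. Since $x''(z_0)\ne0$, the zero $a$ of $x'$ near $z_0$ is an analytic function on $\mathcal X$, and so is $J=y'(a)$.

Let $\ell$ be the linear form in $(\dot u,\dot V_\circ',\dot V_\bullet')$ given by the right side of (1.3) at $z=a$. Then
$$\ell\big(d\Pi(\dot x,\dot y)\big)=-cJ\,\dot x(a),\qquad\ell(\partial_u)=-1/a.\tag{3.3}$$
At the base point, $J=0$ and $d\Pi$ has corank one, so its image is $\ker\ell$. This image does not contain $\partial_u$. Fixing $V_\circ'$ and $V_\bullet'$ therefore defines a smooth curve in $\mathcal X$, tangent to the vector $e=(fx',fy')$ of Lemma 1.3(2).

Normalize $f$ to have residue 1 at $z_0$. Along $e$ we have $\dot x(z_0)=x''(z_0)$, and, at $z_0$,
$$\dot J=\dot y'-\frac{y''\dot x'}{x''}=\frac{x''y'''-y''x'''}{2x''}=x''\cdot\Big(\frac{y'}{x'}\Big)'.$$
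This is non-zero by Proposition 2.4. Differentiating (3.3) along $e$ gives $\ell(d^2\Pi(e,e))\ne0$. In other words, the restriction of $u$ to the curve has a non-degenerate critical point.

By the Morse lemma with parameters, the curve has a local coordinate $t$ such that $u=\hat\rho-t^2$, with $\hat\rho$ analytic in the parameters. Near $u=\rho$, the pair is thus an analytic function of the parameters and of $\sqrt{\hat\rho-u}$.

Near $u=0$, the series converge uniformly in the parameters. On the rest of the sector $|\arg u|\le\pi/\delta$ of the closed disk, there is no cusp. By Lemma 1.3(2) and compactness, the pair extends analytically to a neighborhood of this set, for all nearby parameters.

Hence $M_\circ'+M_\bullet'$ has a single moving square-root singularity in a slightly larger sector. The coefficient of the square root is non-zero at the base point by Theorem 3.1, and therefore nearby. The transfer theorem applies uniformly, as in the proof of [FS, Theorem IX.12], and gives the result with $\rho=\hat\rho$. ∎

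## 4. Application to the Ising model in a magnetic field

Fix $c\in(0,1)$ and a non-zero sequence $(g_k)_{3\le k\le\Delta}$ of non-negative weights. The model in the field $h$ is given by
$$p_k=e^hg_k,\qquad q_k=e^{-h}g_k.$$
By Theorem 3.1, its free energy is
$$\mathsf f(h)=\lim_n\frac1n\log Z_n(h)=-\log\rho(h).$$
This function is even and convex. Its derivative is the *magnetization*, that is, the limiting excess of white over black vertices per face.

### 4.1. Non-zero field

**Theorem 4.1.** *If $p_k\ge q_k$ for all $k$ and $p\ne q$, then the parameters are generic.*

*In particular, the free energy is real-analytic in $(c,h)$ on $(0,1)\times(\mathbb R\setminus\{0\})$, and the counting exponent is $5/2$ there. Every real $h\ne0$ has a complex neighborhood containing no zero of $Z_n$ for $n$ large.*

**Remark 4.2.** The circle property itself fails. With weight $\nu$ per monochromatic edge and 1 per frustrated edge, the maps with three faces give
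$$Z_3=4g_4\nu^2\cosh h+g_3^2\,(8\nu^3\cosh2h+6\nu^2+2).$$
Take $g_3>0$, $g_4$ large and $h=t+i\pi$ with $t$ real. This expression is negative at $t=0$ and positive for large $t$. It therefore has a zero with $\operatorname{Re}h>0$.

*Proof of Theorem 4.1.* We start with the first inequality of Griffiths [Gr]. Fix an uncolored map with root vertex $o$, and identify white and black with the spins $+1$ and $-1$. The edge weights, and the vertex weights
$$\tfrac12(p_k+q_k)+\tfrac12(p_k-q_k)\,\sigma_v,$$
are polynomials in the spins with non-negative coefficients. Expanding their product shows that the weighted sum of $\sigma_o$ over all colorings is non-negative. Summing over maps gives $D_k^\circ\ge D_k^\bullet$ for all $k$.

By Lemma 2.1, $\beta_k^\circ\ge\beta_k^\bullet$ for all $k$. The inequality is strict whenever $p_{k+2}>q_{k+2}$, because $T_{k+1,k+1}=1$. Thus $\Psi_\circ>\Psi_\bullet$ on $s>0$.

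At $u=\rho$, it follows that $\Psi_\bullet<1$ on $[s_2,s_4]$. This means that $[s_2,s_4]\subset(1/s_3,1/s_1)$, that is,
$$s_1s_4<1<s_2s_3.\tag{4.1}$$
Since $s_3\le s_4$, we get $s_1<s_2$, so the parameters are generic. The other statements follow from Proposition 3.3. ∎

### 4.2. Small field

**Theorem 4.3.** *Consider the parameters at $h=0$.*

1. *If they are generic, $\mathsf f$ is real-analytic on $\mathbb R$.*
2. *If they are at coexistence, $\mathsf f'(0^+)>0$.*
3. *If they are critical, $\mathsf f'(h)\sim Ch^{1/5}$ as $h\downarrow0$, for some $C>0$.*

*Proof.* The first case follows from Proposition 3.3 and Theorem 4.1. For the other two, write $\pi_h(u)\in\mathcal X$ for the pair with field $h$, and $\pi_h=\pi_h(\rho(h))$.

*Continuity.* A map with $n$ faces has at most $2n$ weighted vertices. So, as $h\downarrow0$, we have $\rho(h)\to\rho(0)$, and $\pi_h(u)\to\pi_0(u)$ uniformly on compact subsets of $(0,\rho(0))$.

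Suppose that $\pi_h\not\to\pi_0$. For each small $\eta>0$, the intermediate value theorem gives $h_i\to0$ and $u_i\to\rho(0)$ such that $\pi_{h_i}(u_i)$ is at distance $\eta$ from $\pi_0$. A limit point lies in the same fiber of $\Pi$ as $\pi_0$, at distance $\eta$ from it. This contradicts Lemma 1.3(3). So $\pi_h\to\pi_0$.

For $h>0$, the pair $\pi_h$ is analytic in $h$ by Proposition 3.3. It is an isolated solution of algebraic equations, namely the prescribed potentials and $J=0$. It is therefore algebraic in $e^h$, and has a convergent Puiseux expansion at $h=0$.

*A formula for the magnetization.* Define polynomials $N_\circ,N_\bullet$ by
$$N_\circ(s)=z\frac d{dz}\Big[\sum_k\frac{p_kx^k}k\Big]_{>0},\qquad N_\bullet(1/s)=-z\frac d{dz}\Big[\sum_k\frac{q_ky^k}k\Big]_{<0}.$$
By Lemma 2.1, they are non-constant with non-negative coefficients. They coincide at $h=0$. Applying (1.3) to the path $h\mapsto\pi_h$ gives
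$$c(\partial_hy\,x'-\partial_hx\,y')=-\frac1z\Big(N_\circ(s)-N_\bullet(1/s)+\rho'(h)\Big).\tag{4.2}$$
For $h>0$ the cusp is at $s_3$, and the left side vanishes there. Hence
$$\rho(h)\,\mathsf f'(h)=N_\circ(s_3)-N_\bullet(1/s_3).\tag{4.3}$$
At $h=0$, symmetry gives $s_2s_3=1$. At coexistence we thus have $s_3>1$, and (4.3) proves the second case.

*The critical case.* Now all the $s_i$ tend to 1. The function $N_\circ(s)-N_\bullet(1/s)$ has positive derivative, so the right side of (4.2) has a simple zero at $s_3$. Moreover $s_1<s_3$ for $h>0$.

Lemma 3.2 therefore applies with $\varepsilon=h$, $(m,j)=(3,1)$ and $r=h^{1/5}$. It shows that $\phi'$ has two distinct roots. Since $y'=\lambda x'+v'$ with $\lambda\ne0$, we also have $r^{-2}y'(a+r\sigma)\to\lambda\phi'(\sigma)$. Thus
$$s_3-s_1\asymp r,\qquad s_2-s_1=o(r).$$
By (4.1), $s_3/s_2<s_3^2<s_3/s_1$. It follows that $s_3>1$ and $s_3-1\asymp r$.

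It remains to compare $N_\circ$ and $N_\bullet$. The point $s_2$ lies in $[1/s_3,1/s_1]$. This interval has length $O(r)$, and $\Psi_\bullet=1$ at its ends. So
$$\Psi_\circ(s_2)-\Psi_\bullet(s_2)=O(r^2).$$
All the differences $\beta_k^\circ-\beta_k^\bullet$ are non-negative, so each of them is $O(r^2)$. By (2.2), so is $D_1^\circ-D_1^\bullet$. By (2.1), the coefficients of $x(z)$ and $y(P/z)$ differ by $O(r^2)$, and hence so do those of $N_\circ$ and $N_\bullet$.

Now (4.3) gives $\mathsf f'(h)\asymp r=h^{1/5}$, and the Puiseux expansion turns this into an equivalent. ∎

## 5. Explicit computations in the quartic case

All three cases of Theorem 4.3 occur. Take $p_4=q_4=g$ and all other weights zero, and put $\zeta=3gP$, which increases with $u$. Then $\beta_2=3g$ and $\beta_0=3ga_1$, while (2.1) gives $ca_1=P(1-\beta_0)$. Hence
$$\Psi_\circ(s)=\Psi_\bullet(s)=\frac c{s^2}+\frac\zeta{c+\zeta}+\zeta s^2.$$

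By symmetry, $s_1s_4=s_2s_3=1$. The collision $s_2=s_3$ occurs when $\Psi_\circ(1)=1$, that is, when $\zeta=\sqrt c-c$. The collision $s_3=s_4$ occurs when $s_2s_4=1$, that is, when $\zeta=c$. The smaller of these two values is reached first.

The model is thus generic for $\nu<4$, critical for $\nu=4$, and at coexistence for $\nu>4$. This agrees with [BK, To].

## Appendix A. Contraction of black clusters

This appendix proves Lemma 2.3. We compute in two ways the series
$$\mathcal W(x)=\frac ux+\sum_{k\ge1}\frac{W_k^\circ}{x^{k+1}}.$$

### A.1. Two parametrizations

First, for large $z$,
$$\mathcal W(x(z))=V_\circ'(x(z))-cy(z).\tag{A.1}$$
Indeed, both sides vanish at $u=0$. By (1.4), their derivatives in $u$ at fixed $x$ are both equal to $\frac d{dx}\log z(x)$.

For the second expression, expand the edge weights in powers of $c$. This amounts to cutting each edge into segments of alternating colors, with weight $c$ per cut. The end segments have the colors of the endpoints.

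Consider the connected components of the black part. Add to each of them the components of its complement that do not contain the root. The resulting sets are nested or disjoint. Contract each maximal one to a vertex.

We obtain an uncolored rooted planar map. The content of a new vertex of degree $m$ can be chosen independently of the rest of the map. So $W_k^\circ$ counts uncolored maps with root degree $k$, with weight $u$ per face and a weight $\hat p_m(u)$ per non-root vertex of degree $m\ge1$.

The series $\hat p_m$ has non-negative coefficients, and it is non-zero whenever $p_m+q_m>0$. The map with two vertices and $m$ parallel edges gives $\rho^m\hat p_m(\rho)\le W_m^\circ(\rho)$. So $\hat p_m(\rho)$ grows at most exponentially in $m$.

We now use the classical enumeration of maps with prescribed degrees ([BC, BDG], [Ey, Chapter 3]). Let $Q(x)=\sum\hat p_mx^{m-1}$ and $X(w)=S+\sqrt R\,(w+1/w)$, where $R$ and $S$ are defined by
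$$S=[w^0]Q(X),\qquad R=u+\sqrt R\,[w^1]Q(X).\tag{A.2}$$
Then $R$ counts the maps with two distinguished leaves. The series $[w^0]X^k$ counts those with root degree $k$ and a marked face. Finally,
$$\mathcal W(X(w))=[X-Q(X)]_{<0}.\tag{A.3}$$
Coefficientwise in $u$, we have $S\le D_1^\circ$ and $S^2+2R\le D_2^\circ$. So $R$ and $S$ converge at $\rho$. We set
$$A=[w^0]Q'(X),\qquad B=[w^1]Q'(X).$$

### A.2. Proof of Lemma 2.3

Freeze the weights at $\hat p_m(\rho)$, and let the face weight in (A.2) vary in $(0,\rho)$. Differentiate (A.2) in this variable, using $[w^1]Q(X)=\sqrt R\,([w^0]-[w^2])Q'(X)$. This gives
$$(1-A-B)\,(S+2\sqrt R)'=1/\sqrt R .$$
So $A+B<1$, and by monotone convergence $A+B\le1$ at $\rho$. Outside the even case, $\hat p_m>0$ for some odd $m\ge3$, so $B>0$. This proves (2).

By (A.2), $u=R\,(1-[w^1]Q(X)/\sqrt R)$. The second factor is a power series that converges absolutely for $|u|\le\rho$. So $R\ne0$ for $u\ne0$.

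The edge-cutting argument used for $P$, now with two white leaves, gives $|R(u)|<R(\rho)$ on $\mathcal D$. The sum $A+B$ has non-negative coefficients in the $\hat p_m$, $S$ and $\sqrt R$, and it contains a positive power of $\sqrt R$. Hence $|A|+|B|<1$ on $\mathcal D$, which proves (1).

For small $u>0$, the right side of (A.3) converges near $w=\pm1$ and for all $|w|>1$. Write $v_k=[w^k](1-Q'(X))$. Then
$$k\,[w^{-k}](X-Q(X))=\sqrt R\,(v_{k-1}-v_{k+1}).$$
The derivative of (A.3) at $w=\pm1$ is thus a telescoping sum, equal to $-\sqrt R\,(1-A\mp B)\ne0$. On the other side, $z_\pm$ are simple zeros of $x'$, and $y'(z_\pm)\ne0$ by (1.4).

Continue $\mathcal W$ along the real axis from $\pm\infty$. The first point $x_\pm$ where its derivative blows up is $x(z_\pm)$ by (A.1), and it is $X(\pm1)=S\pm2\sqrt R$ by (A.3). Computing the limit of
$$\frac{(\mathcal W(x)-\mathcal W(x_\pm))^2}{x-x_\pm}$$
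in both parametrizations gives
$$\frac{2c^2y'(z_\pm)^2}{x''(z_\pm)}=\pm\sqrt R\,(1-A\mp B)^2.$$
This proves (3). ∎

## Table of notations

| Symbol | Meaning |
|---|---|
| $c=1/\nu$ | ratio of the frustrated to the monochromatic edge weight |
| $p_k,\ q_k$ | weights of white and black vertices of degree $k$ |
| $Z_n,\ \rho,\ \delta$ | partition function with $n$ faces, radius of convergence, period |
| $D_k^\circ,\ D_k^\bullet$ | series of maps with a marked face and root degree $k$ |
| $P$ | series of maps with one leaf of each color |
| $x(z),\ y(z)$ | normalized series of well-charged trees |
| $\Psi_\circ,\ \Psi_\bullet$ | convex functions in (2.3) |
| $s_1,s_3$ and $s_2,s_4$ | positive zeros of $x'$ and of $y'$, in the variable $s=z/\sqrt P$ |
| $\mathsf f(h)$ | free energy in the field $h$ |
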